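\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Conjecture}[Proposition]{Conjecture}
\newtheorem{Problem}[Proposition]{Problem}

\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\f{{\mathbf f}}\def\B{{\mathcal B}}\def\F{{\mathcal F}}\def\LL{{\mathcal L}}
\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\eps{\varepsilon}
\def\bi{{\boldsymbol i}}\def\bj{{\boldsymbol j}}\def\bk{{\boldsymbol k}}
\def\bg{{\boldsymbol g}}\def\ba{{\boldsymbol a}}\def\bb{{\boldsymbol b}}
\def\bn{{\boldsymbol n}}
\def\Lef{\operatorname{Lef}}\def\sub{\operatorname{sub}}
\def\sgn{\operatorname{sgn}}\def\Fl{\operatorname{Fl}}
\def\im{\operatorname{im}}\def\ch{\operatorname{ch}}

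\begin{document}

\title[Semicanonical bases and highest words]{Semicanonical Bases of Symmetrizable Kac-Moody Algebras and Combinatorics of Highest Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the support conjecture of Geiss, Leclerc and Schr\"oer on generalized preprojective algebras. It fails already in type $C_3$. We also construct, in every symmetrizable type, the semicanonical basis which the conjecture was meant to provide. For this we replace Euler characteristics of flag varieties by Lefschetz numbers of a monodromy, and we show that the resulting characters are distinguished by their highest words. In finite type the lexicographically highest words are exactly the good words, and the good Lyndon words give the cuspidal characters of Kleshchev and Ram.
\end{abstract}
\maketitle

\section{Introduction}

Lusztig \cite{L1,L3} realized the enveloping algebra $U(\mathfrak n)$ of the positive part of a symmetric Kac-Moody algebra by constructible functions on varieties of modules over a preprojective algebra. The generic values of these functions on irreducible components single out the semicanonical basis. Geiss, Leclerc and Schr\"oer \cite{GLS1,GLS4} defined preprojective algebras for all symmetrizable Cartan matrices, and proved that the components of maximal dimension form the crystal of $U(\mathfrak n)$. Their functions need not satisfy the Serre relations. They conjectured that the relations hold generically on each maximal component, and deduced from this {\em support conjecture} that a semicanonical basis exists; see also \cite{Ge}.

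We prove that the support conjecture is false (Theorem~\ref{TCounter}), and that a semicanonical basis exists nevertheless (Theorem~\ref{TMain}). We keep the varieties and the components of \cite{GLS4}, but change the functions. The nilpotency relations $\eps_i^{c_i}=0$ are deformed to $\eps_i^{c_i}=t$, and flags are counted by the trace of the monodromy around $t=0$. In Lusztig's setting this changes nothing. In general the new functions do not multiply by convolution, but they do satisfy the Serre relations.

The plan of the proof resembles that of Kleshchev and Ram \cite{KR}. They view the character of a module over a Khovanov-Lauda-Rouquier algebra as a combination of words, identify irreducible modules by their highest words, and finish by counting. We do the same with components. In arbitrary type we compare words by the lengths of their runs, as in \cite{L3,KL,GLS4}. In finite type we show that the lexicographic order of \cite{KR} works too, so that the components are labeled by the good words of \cite{LR,Lec}, see Theorem~\ref{TGood}.

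The deformation parameter $t$ has been used in \cite{GLS5}, and a similar deformation of Khovanov-Lauda-Rouquier algebras in \cite{We}. Our negligible classes are modeled on Lusztig's traceless objects \cite{L2}. The idea of comparing truncated solutions with Lefschetz numbers is due to Denef and Loeser \cite{DL}.

Shi \cite{Sh} has recently shown that the original functions of \cite{GLS4} satisfy the Serre relations of another Cartan matrix, and has studied the algebra they generate and its Serre quotients. A different route to symmetrizable types, through group actions on ordinary preprojective algebras, is taken by Demonet \cite{De}.

\section{Preliminaries}

\subsection{Cartan matrix}
Let $I$ be a finite set and $C=(c_{ij})_{i,j\in I}$ a generalized Cartan matrix. Fix a {\em symmetrizer}, i.e. positive integers $c_i$ with $c_ic_{ij}=c_jc_{ji}$. If $c_{ij}<0$, put
$$
g_{ij}:=\gcd(|c_{ij}|,|c_{ji}|),\qquad f_{ij}:=|c_{ij}|/g_{ij},\qquad k_{ij}:=\gcd(c_i,c_j),
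$$
so that $c_i=k_{ij}f_{ji}$. An acyclic orientation of the Dynkin diagram gives signs $\sgn(i,j)=-\sgn(j,i)$. Let $Q_+:=\bigoplus_i\Z_{\geq0}\al_i$. For $\al=\sum r_i\al_i$ put $q(\al):=\frac12\sum_{i,j}c_ic_{ij}r_ir_j$.

\subsection{Words and the algebra $\f$}
Let ${}'\f$ be the free $\Q$-algebra on generators $\theta_i$ $(i\in I)$, graded by $Q_+$. For a word $\bi=(i_1,\dots,i_d)$ put $\theta_\bi:=\theta_{i_1}\cdots\theta_{i_d}$. Write $\theta_i^{(a)}:=\theta_i^a/a!$. Let $\f$ be the quotient of ${}'\f$ by the ideal generated by
\begin{equation}\label{ESerre}
\sum_{a=0}^{n}(-1)^a\theta_i^{(a)}\theta_j\theta_i^{(n-a)}\qquad(i\neq j,\ n=1-c_{ij}).
\end{equation}
Then $\f\cong U(\mathfrak n)$ by \cite[Theorem 9.11]{Kac}. Let $\f_\Z$ be the subring generated by all $\theta_i^{(a)}$. For $\lambda\in\Z_{\geq0}^I$, the corresponding irreducible integrable module is
$$
V(\lambda)=\f\big/\textstyle\sum_i\f\,\theta_i^{\lambda_i+1},
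$$
see \cite[Corollary 10.4]{Kac}.

We write an element $\de$ of the graded dual ${}'\f^*$ as the combination of words $\sum_\bi\de(\theta_\bi)\,\bi$. The graded dual $\f^*$ is a subspace of ${}'\f^*$. It is a right $\f$-module via $(\de\cdot u)(u'):=\de(uu')$.

\subsection{Lefschetz functions}
Varieties are complex and reduced, and complexes are bounded constructible complexes of $\Q$-vector spaces. A {\em family} is a variety $X$ with a regular function $t$. Morphisms of families preserve $t$. Put $X^0:=t^{-1}(0)$ and $X^\times:=X\setminus X^0$.

For a complex $\F$ on $X^\times$, let $\psi_t\F$ be its complex of nearby cycles, with monodromy $T$. Define
$$
\Lef(\F)(x):=\sum_k(-1)^k\operatorname{tr}\big(T,\mathcal H^k(\psi_t\F)_x\big)\qquad(x\in X^0).
$$
The following properties are immediate from the constructibility of nearby cycles and their compatibility with proper direct images and smooth inverse images, see e.g. \cite[\S4.2]{Di}.
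\begin{enumerate}
\item[(L1)] $\Lef(\F)$ is a constructible function, which depends additively on the class $[\F]$ in the Grothendieck group. It has integer values if $\F$ is defined over $\Z$.
\item[(L2)] If $p:Y\to X$ is proper and $p^{-1}(x)$ is finite, then $\Lef(Rp_!\F)(x)=\sum_{p(y)=x}\Lef(\F)(y)$.
\item[(L3)] If $p:Y\to X$ is smooth, then $\Lef(p^*\F)=\Lef(\F)\circ p$.
\end{enumerate}

\subsection{Negligible classes}
Let $S$ be a family with $S=S^\times$. For $m\geq1$ we have the covering
$$
\rho_m:S[m]:=\{(y,\zeta)\in S\times\C\mid \zeta^m=t(y)\}\to S.
$$
A class in the Grothendieck group of complexes on $S$ is {\em negligible} if it is an integer combination of classes $[\rho_{m!}\mathcal G]$ with $m\geq2$. We write $\equiv$ for equality modulo negligible classes.

\begin{Lemma}\label{LNeg}
Negligible classes are preserved by $Rp_!$ for any morphism $p$ of such families. If $X$ is any family, then $\Lef$ vanishes on the negligible classes of $X^\times$.
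\end{Lemma}
\begin{proof}
The first claim holds because $p$ lifts to the coverings. Next, the stalk of $\psi_t\rho_{m!}\mathcal G$ at $x$ is the cohomology, with coefficients in $\mathcal G$, of the preimage of a Milnor fiber. This preimage is a disjoint union of $m$ parts, one for each value of $\zeta$. The monodromy permutes the parts cyclically, so its trace is zero.
\end{proof}

\begin{Lemma}\label{LProd}
Let $P\to S[c]$ be a fiber bundle with connected structure group, whose fiber $F$ is a projective variety with no odd cohomology. Let $p:Y\to S$ be the associated bundle with fibers $p^{-1}(y)=\prod_{\zeta^c=t(y)}P_{(y,\zeta)}$. Then $[Rp_!\Q]\equiv\chi(F)[\Q_S]$.
\end{Lemma}
\begin{proof}
As the structure group is connected, the cohomology of each fiber of $P$ is canonically $H^*(F)$. Pick a homogeneous basis $\Sigma$ of $H^*(F)$. By the K\"unneth formula, $H^*(p^{-1}(y))$ has a basis labeled by the maps from the set of $c$th roots of $t(y)$ to $\Sigma$. All degrees are even, so no signs occur, and a loop in $S$ permutes this basis by rotating the roots. A rotation orbit of size $m$ contributes the summand $\rho_{m!}\Q$ to $\bigoplus_kR^kp_!\Q$. The orbits of size one are the constant maps, and there are $|\Sigma|=\chi(F)$ of them.
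\end{proof}

\section{Generalized preprojective algebras}

\subsection{The definition and first properties}
For $t\in\C$ put $H_i=H_i(t):=\C[\eps_i]/(\eps_i^{c_i}-t)$. A {\em $\Pi(t)$-module} $M$ consists of finite dimensional $H_i$-modules $M_i$ and linear maps
$$
a_{ij}^{(g)}:M_j\to M_i\qquad(c_{ij}<0,\ 1\leq g\leq g_{ij})
$$
satisfying
\begin{gather}
\eps_i^{f_{ji}}a_{ij}^{(g)}=a_{ij}^{(g)}\eps_j^{f_{ij}},\label{R1}\\
\sum_{j,g}\sum_{f=0}^{f_{ji}-1}\sgn(i,j)\,\eps_i^{f}a_{ij}^{(g)}a_{ji}^{(g)}\eps_i^{f_{ji}-1-f}=0\qquad(i\in I).\label{R2}
\end{gather}
The algebra $\Pi:=\Pi(0)$ is the generalized preprojective algebra of \cite{GLS1}.

The module $M$ is {\em locally free of rank} $\sum r_i\al_i$ if each $M_i$ is free of rank $r_i$ over $H_i$. The algebra $H_i$ is self-injective for every $t$. Hence an injective map between free $H_i$-modules of finite rank splits and has free cokernel. Let $\sub_iM$ be the largest submodule of $M$ contained in $M_i$. Note that $\sub_i(M/\sub_iM)=0$.

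Let $H_{ij}:=\C[z]/(z^{k_{ij}}-t)$, with $z$ acting on $H_i$ as $\eps_i^{f_{ji}}$ and on $M_j$ as $\eps_j^{f_{ij}}$. Following \cite{GLS1}, put $T_i(M):=\bigoplus_{j,g}H_i\otimes_{H_{ij}}M_j$ and define
\begin{align*}
A_i&:T_i(M)\to M_i,& (h\otimes m)_{j,g}&\mapsto\sgn(i,j)\,h\,a_{ij}^{(g)}m,\\
B_i&:M_i\to T_i(M),& m&\mapsto\Big(\sum_{f=0}^{f_{ji}-1}\eps_i^f\otimes a_{ji}^{(g)}\eps_i^{f_{ji}-1-f}m\Big)_{j,g}.
\end{align*}

\begin{Lemma}\label{LAB}
The maps $A_i$ and $B_i$ are $H_i$-linear, the relation (\ref{R2}) says that $A_iB_i=0$, and $\ker B_i=\sub_iM$. If $M$ is locally free of rank $\sum r_j\al_j$, then $T_i(M)$ is free of rank $\sum_{j\neq i}|c_{ij}|r_j$.
\end{Lemma}
\begin{proof}
The map $A_i$ is well defined by (\ref{R1}). The sum $\eps_iB_i(m)-B_i(\eps_im)$ telescopes, and its two remaining terms cancel by (\ref{R1}). The second claim is clear. The elements $1,\eps_i,\dots,\eps_i^{f_{ji}-1}$ form a basis of $H_i$ over $H_{ij}$. So, by (\ref{R1}), $B_i(m)=0$ if and only if all $a_{ji}^{(g)}$ kill $H_im$. Finally, $M_j$ is free of rank $f_{ij}r_j$ over $H_{ij}$.
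\end{proof}

\subsection{Varieties of modules and flags}
Let $\al=\sum r_i\al_i\in Q_+$. Denote by $X_\al$ the family of all pairs $(t,M)$, where $t\in\C$ and $M$ is a $\Pi(t)$-module with $M_i=H_i(t)^{r_i}$. The group $G_\al:=\prod_iGL_{r_i}(H_i(0))$ acts on $X_\al^0$, and its orbits are the isomorphism classes.

Let $\nu=(\nu_1,\dots,\nu_l)$ be a sequence in $Q_+$ with sum $\al$. A {\em flag of type $\nu$} in $M$ is a chain of submodules $0=U^0\subseteq\dots\subseteq U^l=M$ such that $U^k/U^{k-1}$ is locally free of rank $\nu_k$. These flags form a variety $\Fl_\nu(M)$. We identify a word $\bi$ with the sequence $(\al_{i_1},\dots,\al_{i_d})$.

\subsection{Maximal components}
Let $\Lambda_\al\subseteq X^0_\al$ be the constructible set of modules which have a flag of type $\bi$ for some word $\bi$. In \cite{GLS4} the operators $\eps_i$ vary in their conjugacy classes. Fixing them affects neither the set of components nor generic values.

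We need the following results, which make up the geometric construction of the crystal of $\f$.

\begin{Theorem}\label{TGLS} {\rm \cite{GLS4}}
\begin{enumerate}
\item[{\rm (i)}] Every irreducible component of $\Lambda_\al$ has dimension at most $\dim G_\al-q(\al)$. Let $\B_\al$ be the set of components of this dimension, called {\em maximal}. Then $|\B_\al|=\dim\f_\al$.
\item[{\rm (ii)}] Let $Z\in\B_\al$ and $i\in I$. For generic $M\in Z$, the $H_i$-module $\sub_iM$ is free, say of rank $\varphi_i(Z)$, and $M/\sub_iM$ is a generic module of a maximal component $e_iZ$.
\item[{\rm (iii)}] For each $a\geq0$, the map $e_i$ is injective on $\{Z\in\B_\al\mid\varphi_i(Z)=a\}$.
\end{enumerate}
\end{Theorem}

For $Z\in\B_\al$ put
$$
\chi_Z:=\sum_\bi\chi(\Fl_\bi(M))\,\bi\in{}'\f^*\qquad(M\in Z\text{ generic}).
$$
The support conjecture says that every function in the ideal of the convolution algebra generated by the Serre elements vanishes generically on every maximal component. In our notation it reads as follows.

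\begin{Conjecture}\label{Conj} {\rm \cite{GLS4}}
We have $\chi_Z\in\f^*$ for every maximal component $Z$.
\end{Conjecture}

A counterexample is given in section~\ref{SCounter}, which can be read at this point.

\section{Characters of components}

\subsection{Serre relations}
Let $Y_\nu$ be the variety of points of $X_\al^\times$ equipped with a flag of type $\nu$. Let $\pi_\nu:Y_\nu\to X_\al^\times$ be the projection, and put $\LL_\nu:=R\pi_{\nu!}\Q$. Define a linear map $\Psi$ from ${}'\f_\al$ to the constructible functions on $X^0_\al$ by
$$
\Psi(\theta_\bi):=\Lef(\LL_\bi).
$$
Each element of $G_\al$ extends to a change of basis for all $t$ near $0$. Hence $\Psi(u)(M)$ depends only on the isomorphism class of $M$.

\begin{Lemma}\label{LDiv}
If $\nu=(b_1\al_{i_1},\dots,b_l\al_{i_l})$, then $\Psi(\theta_{i_1}^{(b_1)}\cdots\theta_{i_l}^{(b_l)})=\Lef(\LL_\nu)$. In particular, this function has integer values.
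\end{Lemma}
\begin{proof}
Let $\nu'$ be obtained from $\nu$ by replacing one entry $b\al_i$ with $b$ entries $\al_i$. For $t\neq0$, a free $H_i$-module of rank $b$ is the sum of $b$-dimensional eigenspaces of $\eps_i$, one for each $c_i$th root of $t$. A fiber of $Y_{\nu'}\to Y_\nu$ is the product of the varieties of full flags in these eigenspaces. So $[\LL_{\nu'}]\equiv b!\,[\LL_\nu]$ by Lemmas~\ref{LProd} and \ref{LNeg}. Repeat this for every entry, and apply Lemma~\ref{LNeg} and (L1).
\end{proof}

\begin{Proposition}\label{PSerre}
The map $\Psi$ factors through $\f$.
\end{Proposition}
\begin{proof}
Fix $i\neq j$ and words $\bj,\bk$. Put $n:=1-c_{ij}$, $c:=c_i$, and consider the forgetful maps
$$
p_a:Y_{(\bj,\,a\al_i,\,\al_j,\,(n-a)\al_i,\,\bk)}\to S:=Y_{(\bj,\,n\al_i+\al_j,\,\bk)}\qquad(0\leq a\leq n).
$$
By Lemmas~\ref{LDiv} and \ref{LNeg}, it suffices to show that the class
$\xi:=\sum_a(-1)^a[Rp_{a!}\Q]$ is negligible. We may check this on the strata of any stratification of $S$.

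Let $y\in S$, and let $N$ be the subquotient of rank $n\al_i+\al_j$ of the flag $y$. For $\zeta^c=t(y)$, let $J_\zeta$ and $K_\zeta$ be the $\zeta$-eigenspaces of $\eps_i$ on the submodules $\im A_i$ and $\ker B_i$ of $N_i$. A point of $p_a^{-1}(y)$ is a free submodule of $N_i$ of rank $a$ which contains $\im A_i$ and lies in $\ker B_i$. Thus
\begin{equation}\label{EFiber}
p_a^{-1}(y)=\prod_{\zeta^c=t(y)}\{U\mid J_\zeta\subseteq U\subseteq K_\zeta,\ \dim U=a\}.
\end{equation}
By Lemma~\ref{LAB}, the eigenspaces of $\eps_i$ on $T_i(N)$ have dimension $n-1$, and $A_iB_i=0$. So $\dim J_\zeta+(n-\dim K_\zeta)\leq n-1$, that is,
\begin{equation}\label{EGap}
\dim K_\zeta>\dim J_\zeta.
\end{equation}

Let $\mu_c$ be the group of $c$th roots of unity. For $(y,\zeta)\in S[c]$ define
$$
\gamma_{y,\zeta}:\mu_c\to\Z^3,\qquad
\omega\mapsto\big(\dim J_{\omega\zeta},\,\dim K_{\omega\zeta},\,\dim (J_{\omega\zeta}\cap K_{\omega\zeta})\big).
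$$
Stratify $S$ by connected subvarieties $S'$ such that $\gamma_{y,\zeta}$ is locally constant on $S'[c]$. The functions which occur over a stratum $S'$ are the rotations of a single function $\gamma$.

Suppose that $\gamma$ is not constant. Then its stabilizer in $\mu_c$ has order $d<c$. For $y\in S'$, the number $\zeta^d$ is the same for all $\zeta$ with $\gamma_{y,\zeta}=\gamma$. This defines a section of $S'[c/d]\to S'$. So every complex on $S'$ is a direct image from $S'[c/d]$, and its class is negligible.

Now suppose that $\gamma$ is constant, with value $(r,k,e)$. If $e<r$, all the fibers (\ref{EFiber}) over $S'$ are empty. If $e=r$, they are products of Grassmannians of $(a-r)$-planes in the spaces $K_\zeta/J_\zeta$, and these spaces form a vector bundle on $S'[c]$. By Lemma~\ref{LProd} and (\ref{EGap}),
$$
\xi|_{S'}\equiv\sum_{a=r}^k(-1)^a\binom{k-r}{a-r}[\Q_{S'}]=0.\qedhere
$$
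\end{proof}

For $Z\in\B_\al$, we can now define the {\em character} $\de_Z\in\f^*_\al$ by
$$
\de_Z(u):=\Psi(u)(M)\qquad(u\in\f_\al,\ M\in Z\text{ generic}).
$$
If $\al=0$, then $\de_Z(1)=1$.

\subsection{Removing the first run}

\begin{Lemma}\label{LRun}
Let $M\in X^0_\al$, and assume that $\sub_iM$ is free of rank $a$. Then for $b\geq a$ and $u\in\f_{\al-b\al_i}$ we have
$$
\Psi(\theta_i^{(b)}u)(M)=
\begin{cases}
\Psi(u)(M/\sub_iM)&\text{if }b=a,\\
0&\text{if }b>a.
\end{cases}
$$
\end{Lemma}
\begin{proof}
We may assume that $u=\theta_\bj$. Let $Y$ be the family of triples $(t,N,U)$, where $(t,N)\in X_\al$ and $U\subseteq\sub_iN$ is a submodule of dimension $c_ib$, not necessarily free. The projection $p:Y\to X_\al$ is proper. Let $\F$ be the direct image with compact supports of $\Q$ under the map $Y_{(b\al_i,\bj)}\to Y^\times$ which keeps the first step of a flag. By Lemma~\ref{LDiv}, $\Psi(\theta_i^{(b)}u)=\Lef(Rp_!\F)$.

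If $b>a$, then $p^{-1}(M)$ is empty, and we are done by (L2). Let $b=a$. Then $p^{-1}(M)$ is the single point $y=(0,M,\sub_iM)$. By (L2), we have to compute $\Lef(\F)(y)$.

Write $H_i^{r_i}=U_0\oplus U_1$, where $U_0$ and $U_1$ are spanned by the first $a$ and by the remaining basis vectors. We may assume that $\sub_iM=U_0$. The triples with $U\cap U_1=0$ form an open neighborhood of $y$. For such a triple, $U$ is the graph of an $H_i$-linear map $U_0\to U_1$. The corresponding unipotent change of basis identifies the neighborhood with the product of an affine space and the family
$$
W:=\{(t,N)\in X_\al\mid U_0\subseteq\sub_iN\}.
$$
By base change, $\F$ is here the inverse image of $\LL_\bj$ under
$$
W\to X_{\al-a\al_i},\qquad N\mapsto N':=N/U_0.
$$

To recover $N$ from $N'$ we only need the $U_0$-component $A''$ of the map $A_i$. By Lemma~\ref{LAB}, this is an arbitrary $H_i$-linear map $T_i(N')\to U_0$ such that $A''B_i'=0$, where $B_i'$ is the map $B_i$ of $N'$. Indeed, the relations (\ref{R2}) at the other vertices do not involve $A''$, because all $a_{ji}^{(g)}$ kill $U_0$.

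On the open set where $\sub_iN'=0$, the map $B_i'$ is injective, hence split. So $A''\mapsto A''B'_i$ is surjective, and $W$ is a vector bundle over this open set. The open set contains $M/\sub_iM$, and the result follows from (L3).
\end{proof}

Combining this with Theorem~\ref{TGLS}(ii), we get:

\begin{Corollary}\label{CRun}
Let $Z$ be a maximal component and $a=\varphi_i(Z)$. Then $\de_Z\cdot\theta_i^{(a)}=\de_{e_iZ}$ and $\de_Z\cdot\theta_i^{a+1}=0$.
\end{Corollary}

\section{The semicanonical basis}

\subsection{Highest words}
Fix a sequence $s_1,s_2,\dots$ in $I$ in which every letter occurs infinitely often. For a finitely supported sequence $\bb=(b_1,b_2,\dots)$ in $\Z_{\geq0}$, put $\theta^{(\bb)}:=\theta_{s_1}^{(b_1)}\theta_{s_2}^{(b_2)}\cdots$. We order such sequences lexicographically.

Given $Z\in\B_\al$, define $\ba(Z)=(a_1,a_2,\dots)$ by
$$
Z_0:=Z,\qquad a_k:=\varphi_{s_k}(Z_{k-1}),\qquad Z_k:=e_{s_k}Z_{k-1}.
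$$
A non-zero module in $\Lambda_\al$ has $\sub_i\neq0$ for some $i$. Hence $Z_k\in\B_0$ for large $k$. The next lemma says that $s_1^{a_1}s_2^{a_2}\cdots$ is the highest word of $\de_Z$ with respect to run lengths, and that it determines $Z$.

\begin{Lemma}\label{LHW}
The map $Z\mapsto\ba(Z)$ is injective. Moreover, $\de_Z(\theta^{(\ba(Z))})=1$, and $\de_Z(\theta^{(\bb)})=0$ for $\bb>\ba(Z)$.
\end{Lemma}
\begin{proof}
By Theorem~\ref{TGLS}(iii), $Z_{k-1}$ is determined by $Z_k$ and $a_k$. This gives the first claim. For the other two, apply Corollary~\ref{CRun} repeatedly.
\end{proof}

\subsection{The basis}
We are ready for the main theorem. The matrix $C$ and its symmetrizer are arbitrary.

\begin{Theorem}\label{TMain}
Let $\al\in Q_+$. Then:
\begin{enumerate}
\item[{\rm (i)}] $\{\de_Z\mid Z\in\B_\al\}$ is a basis of $\f_\al^*$. Equivalently, for each $Z\in\B_\al$ there is a unique $S_Z\in\f_\al$ such that $\Psi(S_Z)$ has generic value $1$ on $Z$ and generic value $0$ on every other maximal component.
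\item[{\rm (ii)}] $\{S_Z\mid Z\in\B_\al\}$ is a $\Z$-basis of $(\f_\Z)_\al$.
\item[{\rm (iii)}] For $i\in I$ and $n\geq0$, the space $(\theta_i^n\f)_\al$ is spanned by the $S_Z$ with $\varphi_i(Z)\geq n$. The space $(\f\theta_i^n)_\al$ is also spanned by a subset of the basis.
\item[{\rm (iv)}] For every $\lambda$, the non-zero images of the $S_Z$ form a basis of the degree $\al$ component of $V(\lambda)$.
\item[{\rm (v)}] If $C$ is symmetric and all $c_i=1$, then $\{S_Z\}$ is Lusztig's semicanonical basis.
\end{enumerate}
\end{Theorem}
\begin{proof}
By Lemma~\ref{LHW}, the matrix $\big(\de_Z(\theta^{(\ba(Z'))})\big)_{Z,Z'\in\B_\al}$ is unitriangular. So the $\de_Z$ are linearly independent. They lie in $\f^*_\al$ by Proposition~\ref{PSerre}, and there are $\dim\f_\al$ of them by Theorem~\ref{TGLS}(i). This proves (i).

By Lemma~\ref{LDiv}, each $\de_Z$ has integer values on $\f_\Z$. Hence $(\f_\Z)_\al$ lies in the $\Z$-span of the $S_Z$. Conversely, the above matrix is invertible over $\Z$, so each $S_Z$ is an integer combination of the monomials $\theta^{(\ba(Z'))}$. This proves (ii).

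The basis does not depend on the sequence $s_1,s_2,\dots$, so for (iii) we may take $s_1=i$. If $\varphi_i(Z)<n$, then $\de_Z$ kills $\theta_i^n\f$ by Corollary~\ref{CRun}. So $(\theta_i^n\f)_\al$ lies in the span of the $S_Z$ with $\varphi_i(Z)\geq n$. It also contains the linearly independent monomials $\theta^{(\ba(Z))}$ for these $Z$. Therefore the two spaces are equal.

To pass to the other side, identify $H_i$ with its dual by pairing $h,h'$ to the coefficient of $\eps_i^{c_i-1}$ in $hh'$. Replacing $a_{ij}^{(g)}$ by the transpose of $a_{ji}^{(g)}$ preserves (\ref{R1}) and (\ref{R2}). This gives an automorphism of the family $X_\al$ which reverses the types of flags and permutes $\B_\al$. Hence the anti-automorphism of $\f$ fixing all $\theta_i$ permutes the $S_Z$. This completes (iii), and (iv) follows.

In the situation of (v), each $\eps_i$ is the scalar $t$ and the relations do not involve $t$. So $X_\al=\C\times X_\al^0$, the monodromy is trivial, and $\Psi(\theta_\bi)(M)=\chi(\Fl_\bi(M))$. Moreover, $\Lambda_\al$ is Lusztig's nilpotent variety, all of whose components are maximal \cite{L1}. Thus (i) becomes the definition in \cite{L3}.
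\end{proof}

\section{Good words and cuspidal components}
In this section $C$ is of finite type. Fix any total order on $I$, and order words lexicographically. For a non-zero $\de\in\f^*_\al$, let $\max(\de)$ be the largest word occurring in $\de$. Words of this form are called {\em good}.

\subsection{Good Lyndon words}
We recall some facts from \cite{LR,Lec} and \cite[\S\S5,7]{KR}. For each positive root $\be$ there is exactly one good Lyndon word $\bi(\be)$ of weight $\be$, and it is the smallest good word of this weight. Number the positive roots so that $\bi(\be_1)>\dots>\bi(\be_N)$. The good words are
$$
\bg(\bn):=\bi(\be_1)^{n_1}\cdots\bi(\be_N)^{n_N}\qquad(\bn\in\Z_{\geq0}^N).
$$
In a fixed weight, their order agrees with the lexicographic order on the tuples $\bn$. The numbering of the roots is convex, so there is a reduced expression $r_{i_1}\cdots r_{i_N}$ of the longest Weyl group element with $\be_k=r_{i_1}\cdots r_{i_{k-1}}(\al_{i_k})$.

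Let $\ch L_\be$ and $\ch\Delta(\bg)$ be the characters at $q=1$ of the cuspidal and standard modules of \cite{KR}. They have non-negative coefficients, and $\Delta(\bi(\be))=L_\be$. The $\ch\Delta(\bg)$ form a $\Z$-basis of the graded dual of $\f_\Z$, and $\max(\ch\Delta(\bg))=\bg$. In particular, specializing $q$ to $1$ does not change the set of good words.

Let $x_k\in\mathfrak n$ be the standard bracketing of $\bi(\be_k)$. By \cite[Theorem 5.1]{Reu},
\begin{equation}\label{ETri}
x_1^{n_1}\cdots x_N^{n_N}\in\theta_{\bg(\bn)}+\sum_{\bj>\bg(\bn)}\Z\,\theta_\bj.
\end{equation}
Since $\bi(\be_k)$ is good, it follows that $x_k$ is a non-zero root vector for $\be_k$.

\begin{Lemma}\label{LGreedy}
Let $0\neq\de\in\f^*_\al$. Put $v_0:=\de$ and $v_k:=v_{k-1}\cdot x_k^{n_k}$, where $n_k$ is maximal such that this vector is non-zero. Then $v_N\in\f^*_0$ and $\max(\de)=\bg(\bn)$.
\end{Lemma}
\begin{proof}
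By convexity, $x_k$ normalizes the span of $x_1,\dots,x_{k-1}$. By induction, $v_k$ is killed by $x_1,\dots,x_k$. So $v_N$ is killed by $\mathfrak n$, i.e. it has degree $0$. Therefore $\bn$ is the largest tuple with $\de(x_1^{n_1}\cdots x_N^{n_N})\neq0$. By (\ref{ETri}), the tuple of the good word $\max(\de)$ has the same property.
\end{proof}

\subsection{Labeling of components}
The dual $V(\lambda)^*\subseteq\f^*$ is a finite dimensional right module over the semisimple Lie algebra of $C$. So the usual lifts $\dot r_i$ of the simple reflections act on it. By Theorem~\ref{TMain}(iii), it is spanned by the characters $\de_Z$ which it contains. The following reflection argument is of the kind used for biperfect bases in \cite{BKK}.

\begin{Lemma}\label{LRefl}
If $\de_Z\in V(\lambda)^*$ and $\varphi_i(Z)=0$, then $\de_Z\cdot\dot r_i$ is proportional to the character of a maximal component.
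\end{Lemma}
\begin{proof}
The vector $\de_Z$ is killed by $\theta_i$. So it generates an irreducible module, of dimension $m+1$ say, over the $i$th copy of $\mathfrak{sl}_2$. The opposite extreme vector $v:=\de_Z\cdot\dot r_i$ satisfies $v\cdot\theta_i^{(m)}=\pm\de_Z$ and $v\cdot\theta_i^{m+1}=0$.

Expand $v$ in the characters $\de_{Z'}$. The operator $\theta_i^m$ is injective on the weight space of $V(\lambda)^*$ containing $v$, so every $Z'$ which occurs has $\varphi_i(Z')\geq m$. Let $a$ be the largest of these numbers. By Corollary~\ref{CRun} and Theorem~\ref{TGLS}(iii), $\theta_i^{(a)}$ sends the terms with $\varphi_i(Z')=a$ to multiples of distinct characters, and kills the other terms. Hence $a=m$. Now $v\cdot\theta_i^{(m)}=\pm\de_Z$ shows that there is only one term.
\end{proof}

\begin{Theorem}\label{TGood}
Let $C$ be of finite type and $\al\in Q_+$. Then:
\begin{enumerate}
\item[{\rm (i)}] The map $Z\mapsto\max(\de_Z)$ is a bijection from $\B_\al$ to the set of good words of weight $\al$. Denote its inverse by $\bg\mapsto Z(\bg)$.
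\item[{\rm (ii)}] $\ch\Delta(\bg)\in\pm\de_{Z(\bg)}+\sum_{\bg'<\bg}\Z\,\de_{Z(\bg')}$.
\item[{\rm (iii)}] $\de_{Z(\bi(\be))}=\ch L_\be$ for every positive root $\be$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Choose $\lambda$ so large that $\f_\al^*\subseteq V(\lambda)^*$. Apply Lemma~\ref{LGreedy} to $\de_Z$, and let $\ell_k$ be the line through $v_k\cdot\dot r_{i_1}\cdots\dot r_{i_k}$. Conjugation by $\dot r_{i_1}\cdots\dot r_{i_{k-1}}$ takes $\theta_{i_k}$ to a multiple of $x_k$. So
$$
\ell_k=\ell_{k-1}\cdot\theta_{i_k}^{n_k}\dot r_{i_k},\qquad \ell_{k-1}\cdot\theta_{i_k}^{n_k+1}=0.
$$
By Corollary~\ref{CRun}, Lemma~\ref{LRefl} and induction, every $\ell_k$ is spanned by the character of a maximal component. By Theorem~\ref{TGLS}(iii), $\ell_{k-1}$ is then determined by $\ell_k$ and $n_k$. The line $\ell_N$ does not depend on $Z$, because $v_N\in\f_0^*$. Hence $Z$ is determined by $\bn$, that is, by $\max(\de_Z)$. Both sets in (i) have $\dim\f_\al$ elements, so (i) follows.

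By (i) and Theorem~\ref{TMain}(ii), the elements $\de_{Z(\bg)}$ and the elements $\ch\Delta(\bg)$ form two $\Z$-bases of one lattice, with the same highest words. This gives (ii). As $\bi(\be)$ is the smallest good word of its weight, we get $\de_{Z(\bi(\be))}=\pm\ch L_\be$. The sign is positive by Lemma~\ref{LHW}.
\end{proof}

\section{The support conjecture}\label{SCounter}

\subsection{Type $C_3$}
Let $I=\{1,2,3\}$, and
\begin{equation}\label{EC3}
C=\begin{pmatrix}2&-1&0\\-2&2&-1\\0&-1&2\end{pmatrix},\qquad(c_1,c_2,c_3)=(2,1,1).
\end{equation}
We take $\sgn(1,2)=\sgn(2,3)=1$. Other orientations are handled by changing the sign of an arrow. Write $\eps:=\eps_1$ and $H:=\C[\eps]/(\eps^2)$. The relations of $\Pi$ are
$$
\eps\, a_{12}a_{21}+a_{12}a_{21}\eps=0,\qquad a_{21}a_{12}=a_{23}a_{32},\qquad a_{32}a_{23}=0.
$$

Define a module $M$ of rank $\al=3\al_1+4\al_2+2\al_3$ by
$$
M_1=Hx\oplus Hy\oplus Hu,\qquad M_2=\langle v_1,v_2,w_1,w_2\rangle,\qquad M_3=\langle z_1,z_2\rangle,
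$$
\begin{align*}
a_{12}&:\ w_1\mapsto x,\quad w_2\mapsto \eps x+u,\quad v_1\mapsto y,\quad v_2\mapsto-\eps y;\\
a_{21}&:\ x\mapsto v_1,\quad \eps x\mapsto v_2,\quad Hy\oplus Hu\to0;\\
a_{32}&:\ w_k\mapsto z_k,\quad v_k\mapsto0;\qquad\qquad a_{23}:\ z_k\mapsto v_k\qquad(k=1,2).
\end{align*}
The map $a_{12}a_{21}$ sends $x$ to $y$ and $\eps x$ to $-\eps y$, and kills $Hy\oplus Hu$. So it anticommutes with $\eps$. Both $a_{21}a_{12}$ and $a_{23}a_{32}$ send $w_k$ to $v_k$ and kill $v_k$. Finally, $a_{32}a_{23}=0$. Thus $M$ is a $\Pi$-module.

Put $P:=a_{21}a_{12}$ and $P':=a_{21}\eps a_{12}$. For $w=\lambda w_1+\mu w_2$ with $\lambda,\mu\in\C$, we have
\begin{equation}\label{EPP}
Pw=\lambda v_1+\mu v_2,\qquad P'w=\lambda v_2.
\end{equation}

\begin{Lemma}\label{LFlags}
Let $\bk=(3,2,2,1,3,2)$. Then
$$
\Fl_{(1,1,2)\bk}(M)=\Fl_{(2,1,1)\bk}(M)=\varnothing,\qquad \Fl_{(1,2,1)\bk}(M)\cong\mathbb A^1\times\mathbb P^1.
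$$
\end{Lemma}
\begin{proof}
Let $U\subset U'$ be the third and sixth steps of a flag of one of these types. Their ranks are $2\al_1+\al_2$ and $2\al_1+3\al_2+\al_3$, so $U_1=U_1'$.

The map $a_{32}$ has kernel $\langle v_1,v_2\rangle$, and it sends the $3$-dimensional space $U'_2$ into the line $U'_3$. Hence $U_2'=\langle v_1,v_2,w\rangle$ for some non-zero $w=\lambda w_1+\mu w_2$. As $a_{12}w\in U_1$, the line $U_2$ contains $Pw$ and $P'w$. By (\ref{EPP}), this forces $\lambda^2=0$. It follows that
$$
U=Hy\oplus H(\eps x+u)\oplus\C v_2,\qquad U'=U\oplus\langle v_1,w_2,z_2\rangle.
$$
These are indeed locally free submodules. It remains to find the flags in $U$, $U'/U$ and $M/U'$.

Both $a_{21}$ and $a_{12}$ are non-zero on $U$. So $U$ has no flags of type $(1,1,2)$ or $(2,1,1)$. A flag of type $(1,2,1)$ in $U$ is given by a free submodule of rank one of $U_1\cap\ker a_{21}=Hy\oplus\C\eps u$ which contains $\eps y$. These submodules are the $H(y+\kappa\eps u)$ with $\kappa\in\C$, and they form an affine line.

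A flag of type $(3,2,2)$ in $U'/U$ starts with $\C z_2$ and continues with an arbitrary line in $\langle v_1,w_2\rangle$. This gives a projective line. Finally, $a_{21}$ and $a_{23}$ vanish on $M/U'$, so this module has exactly one flag of type $(1,3,2)$.
\end{proof}

\begin{Lemma}\label{LDense}
The orbit of $M$ is dense in a maximal component $Z$ of $\Lambda_\al$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{LFlags}, $M\in\Lambda_\al$. The module $M$ is generated by $w_1$ and $w_2$. So an endomorphism $\phi$ is determined by the pair $\phi(w_1),\phi(w_2)\in M_2$. Since $Pw_2=P'w_1$, we have $P\phi(w_2)=P'\phi(w_1)$. As $P$ has rank two, this imposes two independent linear conditions. Hence
$$
\dim\operatorname{End}(M)\leq 8-2=6.
$$
On the other hand, $q(\al)=18+16+4-24-8=6$. So the orbit of $M$ has dimension at least $\dim G_\al-q(\al)$, and we conclude by Theorem~\ref{TGLS}(i).
\end{proof}

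\begin{Theorem}\label{TCounter}
Conjecture~\ref{Conj} fails whenever the Cartan matrix and its symmetrizer restrict to (\ref{EC3}) on three vertices. In particular, it fails in types $C_n$ $(n\geq3)$ and $F_4$ with the minimal symmetrizer.
\end{Theorem}
\begin{proof}
Extend $M$ by zero at the other vertices. By Lemmas~\ref{LFlags} and \ref{LDense},
$$
\chi_Z\big((\theta_1^{(2)}\theta_2-\theta_1\theta_2\theta_1+\theta_2\theta_1^{(2)})\,\theta_\bk\big)=-\chi(\mathbb A^1\times\mathbb P^1)=-2.
$$
The argument of $\chi_Z$ lies in the ideal generated by (\ref{ESerre}), so $\chi_Z\notin\f^*$.
\end{proof}

\subsection{Remarks}
The example shows why monodromy helps. The formulas defining $M$ give a $\Pi(t)$-module for every $t$. In this module $P'w=t\mu v_1+\lambda v_2$, so the equation $\lambda^2=0$ in the proof of Lemma~\ref{LFlags} becomes $\lambda^2=t\mu^2$. The Euler characteristic counts the double solution at $t=0$ once. The monodromy exchanges the two nearby solutions, and has trace zero on them.

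Our example leaves types $B_n$ and $G_2$, as well as non-minimal symmetrizers, undecided.

\begin{Problem}
Describe the Cartan matrices and symmetrizers for which $\chi_Z=\de_Z$ for all maximal components $Z$.
\end{Problem}

\end{document}
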